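\documentclass[reqno, 12pt]{amsart}
\usepackage{amsthm, amsmath, amssymb, fullpage, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\DynDom}{DynDom}

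\begin{document}

\title[Primitive Points and Integrable Maps]{The Lang--Trotter Primitive Point Conjecture over Function Fields and the Orbits of Integrable Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Over a finite field, an integrable map acts on its invariant abelian varieties by translations, whose orders are the lengths of its orbits. We prove that a section of infinite order of a non-isotrivial elliptic surface over $\F_q$ generates a subgroup of bounded index in all but an arbitrarily small proportion of the fibers, uniformly in $q$. This yields the Lang--Trotter conjecture on primitive points for every non-isotrivial elliptic curve over a global function field. Earlier results needed a subgroup of large rank in place of a single point. We produce the missing rank by moving the section along isogenies. As applications, we describe the periods of planar integrable maps over finite fields and disprove a conjecture on the density of well-defined orbits. We also prove Weinreich's collapse conjecture for the pentagram map on twisted $4$-gons in odd characteristic.
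\end{abstract}

\section{Introduction}

\subsection{Main result}
The pentagram map, like the QRT maps of the plane, is essentially a translation on a family of abelian varieties. Weinreich \cite{Wei} established this for the pentagram map in odd characteristic, and used it to conjecture that almost every orbit over a large finite field degenerates. His heuristic rests on the assumption that the translation usually generates most of the group of rational points of its fiber. Already for elliptic curves, this assumption is the function field case of a problem posed by Lang and Trotter in 1977 \cite{LT}, the elliptic analogue of Artin's conjecture on primitive roots. This paper solves that case.

\begin{defn}\label{def_family}
A \emph{family} over $\F_q$ is a triple $(B,E,P)$ of the following kind.
\begin{itemize}
\item $B$ is a smooth, geometrically irreducible affine curve over $\F_q$.
\item $E\to B$ is an elliptic curve with nonconstant $j$-invariant, given by a Weierstrass equation with coefficients $a_i\in\cO(B)$.
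\item $P\in E(B)$ is a section of infinite order.
\end{itemize}
Its \emph{complexity} is the maximum of the genus of $B$ and the degrees of the functions $a_i$ and $x(P)$. The \emph{index} at $b\in B(\F_q)$ is
\[
i(b)=[E_b(\F_q):\langle P_b\rangle].
\]
We call $P$ \emph{primitive} at $b$ if $i(b)=1$.
\end{defn}

Counting the zeros of the sections $nP$ shows that $P_b$ usually has order at least about $q^{1/3}$. Our main theorem replaces this by the true order of magnitude.

\begin{thm}\label{thm_main}
For all $D\geq1$ and $\epsilon>0$, there are constants $L$ and $q_1$ with the following property. For every prime power $q\geq q_1$ and every family over $\F_q$ of complexity at most $D$,
\[
\#\{b\in B(\F_q): i(b)>L\}\leq\epsilon q.
\]
\end{thm}

There is no restriction on the characteristic, and $q$ may be prime. For a fixed family, we obtain the asymptotic formula predicted by the heuristic of Lang and Trotter. For a prime $\ell\nmid q$, set
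\[
w_\ell(q)=\begin{cases}\dfrac1{\ell(\ell-1)}, & \ell\nmid q-1,\\[3mm] \dfrac1{\ell^2}+\dfrac1{\ell(\ell^2-1)}, & \ell\mid q-1.\end{cases}
\]

\begin{thm}[Lang--Trotter over function fields]\label{thm_LT}
Let $(B,E,P)$ be a family over $\F_{q_0}$, and write $q=q_0^r$. There are an integer $z$ and a periodic function $c(r)\geq0$, defined by a Chebotarev condition at the primes $\ell\leq z$, such that as $r\to\infty$,
\[
\frac{\#\{b\in B(\F_q):\langle P_b\rangle=E_b(\F_q)\}}{q}=c(r)\prod_{\ell>z}\bigl(1-w_\ell(q)\bigr)+o(1).
\]
If $P$ is primitive at some $b\in B(\F_{q_0^r})$ with $E_b$ ordinary, then $c(r)>0$.
\end{thm}

So if a point of infinite order on a non-isotrivial elliptic curve over a global function field is primitive at a single place of good ordinary reduction, then it is primitive at infinitely many places. In fact it is primitive at a positive proportion of the places of degree $r$, for all large $r$ in an arithmetic progression.

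We now turn to dynamics.

\begin{defn}\label{def_dyn}
The \emph{dynamical domain} $\DynDom(f)$ of a rational self-map $f$ is the set of points whose forward orbit never meets the indeterminacy locus $\Ind f$.

A birational self-map $f$ of a geometrically irreducible surface $X$ is \emph{elliptic integrable} if it has infinite order and preserves each fiber of a rational map $X\dashrightarrow B$ to a curve, whose generic fiber is birational to a smooth genus one curve with nonconstant $j$-invariant. The \emph{period} of a point is computed on the smooth projective model of its fiber.
\end{defn}

\begin{cor}\label{cor_planar}
Let $f\colon X\dashrightarrow X$ be elliptic integrable.
\begin{enumerate}
\item Suppose that $f$ is defined over a finite field or a number field, and let $\F_q$ range over its finite extensions or its residue fields, respectively. For each $\epsilon>0$ there is an $L$ such that, for all large $q$, all but $\epsilon q^2$ points of $X(\F_q)$ have period $(q+O(\sqrt q))/m$ for some integer $1\leq m\leq L$.
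\item Suppose that $X=\PP^2$ and that $f$ is defined over $\F_{q_0}$. Then
\[
0<\liminf_{r\to\infty}\frac{\#\bigl(\DynDom(f)\cap\PP^2(\F_{q_0^r})\bigr)}{\#\PP^2(\F_{q_0^r})}<1.
\]
\end{enumerate}
\end{cor}

Part (1) proves that the normalized periods concentrate at $1,\frac12,\frac13,\dots$, with no mass escaping to $0$. This is the step structure observed by Jogia, Roberts and Vivaldi \cite{JRV}. Conjecture 18.10(b) of the survey \cite{BIJ}, as quoted in \cite[\S8]{Wei}, asserts that the ratio in part (2) tends to $1$ for every rational self-map of projective space. Part (2) shows that it fails for every elliptic integrable map of the plane.

With invariant abelian surfaces, the dynamical domain can have density $0$. Our last result is the first case of \cite[Conjecture 8.3]{Wei}.

\begin{thm}\label{thm_collapse}
Let $p$ be an odd prime, and let $f$ be the pentagram map on the moduli space $\cT_4$ of twisted $4$-gons. Then
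\[
\lim_{r\to\infty}\frac{\#\bigl(\DynDom(f)\cap\cT_4(\F_{p^r})\bigr)}{\#\cT_4(\F_{p^r})}=0.
\]
\end{thm}

\begin{remark}
We do not prove the collapse conjecture for $n$-gons with $n\geq5$, or for $p=2$. For odd $p$ and all $n$, Proposition \ref{prop_criterion} reduces it to a lower bound on the order of one section. We also prove nothing about the Lang--Trotter conjecture for a fixed curve over $\mathbb Q$.
\end{remark}

\subsection{Sketch of proof of Theorem \ref{thm_main}}
The main task is to show that $i(b)$ rarely has a large prime factor $\ell$. For $\ell\leq q^{1/16}$ this follows from the Weil bound. For larger $\ell$, the essential case is that $\ell$ divides $\#E_b(\F_q)$ and $P_b\in\ell E_b(\F_q)$. Call such a fiber bad. If we had $32$ independent sections, all lying in $\ell E_b(\F_q)$, the pigeonhole principle would give a short linear relation among them, and short relations hold on few fibers. But we have only one section.

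We borrow the others from isogenous fibers. Suppose that a positive proportion of the fibers are bad. In the graph of $\F_q$-isogenies of suitable bounded degrees, many elliptic curves $A$ then have a large number of bad neighbors $E_{b_1},E_{b_2},\dots$. Isogenous curves have the same number of points, and this number has at most $16$ large prime factors. So many of the neighbors are bad for the same prime $\ell$, and the images of their points $P_{b_i}$ all lie in $\ell A(\F_q)$.

These images are specializations of sections over a fiber product of Hecke correspondences. We use Kummer theory to prove that the sections are independent when the degrees of the isogenies grow quickly enough. The pigeonhole argument then applies and gives a contradiction.

\subsection{Road map}
Earlier work is discussed in Section \ref{sect_related}. Section \ref{sect_division} collects facts about heights and division fields, and Section \ref{sect_indep} proves the independence statement. Theorem \ref{thm_main} is proved in Section \ref{sect_index}, Theorem \ref{thm_LT} in Section \ref{sect_density}, and Corollary \ref{cor_planar} in Section \ref{sect_planar}. Section \ref{sect_penta} treats the pentagram map and does not depend on Sections \ref{sect_division}--\ref{sect_planar}.

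\section{Related work}\label{sect_related}

Artin's conjecture was proved over function fields by Bilharz \cite{Bil}, given the Riemann hypothesis for curves, and over $\mathbb Q$ by Hooley \cite{Hoo} under GRH. In the elliptic analogue the division fields are much larger, and even the Riemann hypothesis leaves a wide range of primes $\ell$ untreated.

Gupta and Murty \cite{GM86} obtained results under GRH for curves with complex multiplication, and for other curves when the point is replaced by a subgroup of large rank; see also \cite{AGM}. The closest antecedent of Theorem \ref{thm_LT} is the work of Hall and Voloch \cite{HV}, who treat non-isotrivial curves over function fields, again for subgroups of large rank. To our knowledge, the case of a single point was open. For other results on the orders of points over finite fields, see \cite{KMS}.

Our treatment of small primes follows \cite{LT,GM86,HV}, and the device of counting short relations is that of Gupta and Murty. The principle that only a few of many independent elements can be exceptional goes back to \cite{GM84,HB}. The Kummer theory in Section \ref{sect_division} is standard. The new ingredient is the use of isogenous fibers, in Sections \ref{sect_indep} and \ref{sub_large}. Proposition \ref{prop_indep} is in the spirit of Ihara's lemma, although the proof does not use it.

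Period distributions of planar integrable maps modulo primes were studied in \cite{JRV}; see also the introduction of \cite{RV}. The pentagram map is due to Schwartz \cite{Sch}. It was shown to be integrable by Ovsienko, Schwartz and Tabachnikov \cite{OST}, and was linearized on Jacobians by Soloviev \cite{Sol} over $\mathbb C$ and by Weinreich \cite{Wei} in odd characteristic.

\section{Heights and division fields}\label{sect_division}

In Sections \ref{sect_division}--\ref{sect_index}, we fix a family $(B,E,P)$ over $\F_q$ of complexity at most $D$. Implied constants, and the rate of convergence in $o(q)$, depend only on $D$ unless stated otherwise. Let $p$ be the characteristic, let $k=\bar\F_q$, and let $K=k(B)$. Let $d=O(1)$ be the degree of $j(E)\in K$.

Let $Y=\A^1\smallsetminus\{0,1728\}$, with coordinate $j$, and let $\cE\to Y$ be the elliptic curve
\[
y^2+xy=x^3-\frac{36}{j-1728}\,x-\frac1{j-1728},
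\]
which has invariant $j$. An elliptic curve with invariant in $Y$ has automorphism group $\{\pm1\}$, so it is a quadratic twist of the corresponding fiber of $\cE$.

\subsection{Heights}
For a finite extension $F/K$ and $Q\in E(F)$, let
\[
\hat h_F(Q)=\lim_{n\to\infty} n^{-2}\deg_F x(nQ)
\]
be the canonical height, where $\deg_F$ is the degree of a function on the curve with function field $F$. This is a nonnegative quadratic form, independent of the Weierstrass equation. It is multiplied by the degree under field extensions and under isogenies.

The numerator and denominator of the duplication formula have resultant equal to the square of the discriminant. Hence $\deg_Fx(2Q)=4\deg_Fx(Q)+O([F:K])$, and telescoping gives
\begin{equation}\label{eq_height}
\deg_F x(Q)=\hat h_F(Q)+O([F:K]).
\end{equation}
In particular $\hat h_K(P)=O(1)$. The same estimate holds for $\cE$ over $k(j)$.

\begin{lemma}\label{lem_indiv}
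There is an $m_0$, depending only on $D$, such that $P\notin mE(K)$ for all $m>m_0$.
\end{lemma}

\begin{proof}
By Shioda's formula \cite[\S8]{Shi}, the height $\hat h_K$ is positive on points of infinite order and takes values in $\frac1N\Z$, where $N$ is the least common multiple of the orders of the component groups of the singular fibers. These orders are at most $\max(4,d)$, so $N=O(1)$. If $P=mP'$, then $1/N\leq\hat h_K(P')=\hat h_K(P)/m^2$.
\end{proof}

\subsection{Division fields}
We use Igusa's theorem \cite{Igu}: if $p\nmid n$, then the Galois action on $\cE[n]$ over $k(j)$ surjects onto $\SL_2(\Z/n\Z)/\{\pm1\}$.

In the next two lemmas, $A$ is an elliptic curve over a field $K_0\supset k$. We assume that $j(A)\notin k$ and that $e=[K_0:k(j(A))]$ is finite. We let $m\neq p$ be a prime with $m>\max(e,2)$.

\begin{lemma}\label{lem_kummer}
The Galois group of $K_0$ acts on $A[m]$ through all of $\SL_2(\F_m)$. If $X\in A(K_0)$ is not in $mA(K_0)$, then it acts on the affine plane $\{R: mR=X\}$ through all of $A[m]\rtimes\SL_2(\F_m)$.
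\end{lemma}

\begin{proof}
By Igusa's theorem, the image in $\PSL_2(\F_m)$ has index at most $e<m$. An element of order $m$ acts trivially on a set of fewer than $m$ cosets, so it lies in this image. Hence the image in $\SL_2(\F_m)$ contains $u$ or $-u$ for each unipotent $u$, and so it contains $u^2$. These elements generate $\SL_2(\F_m)$.

The translations in the image $G$ of the affine action form an $\SL_2(\F_m)$-stable subspace of $A[m]$. If this subspace were $0$, then the element of $G$ above $-1$ would be central. Its unique fixed point would be fixed by $G$, giving $X\in mA(K_0)$.
\end{proof}

\begin{lemma}\label{lem_small_ext}
Let $F/K_0$ be an extension of degree less than $m^2-1$.
\begin{enumerate}
\item The group $A(F)$ has no point of order $m$.
\item If $R\in A(F)$ and $mR\in A(K_0)$, then $R\in A(K_0)$.
\item Let $\psi\colon A'\to A$ be an isogeny of degree $m$ over $F$. If $X\in A(K_0)\cap\psi(A'(F))$, then $X\in mA(K_0)$.
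\end{enumerate}
\end{lemma}

\begin{proof}
An object defined over $F$ has at most $[F:K_0]$ conjugates over $K_0$. We compare this bound with Lemma \ref{lem_kummer}.

(1) A point of order $m$ has $m^2-1$ conjugates.

(2) If $mR\notin mA(K_0)$, then $R$ has $m^2$ conjugates. So $mR=mR'$ with $R'\in A(K_0)$, and $R=R'$ by (1).

(3) Write $X=\psi(X')$ with $X'\in A'(F)$, and let $\hat\psi$ be the dual isogeny. The set $\hat\psi^{-1}(X')$ is defined over $F$, and it is a line in the affine plane $\{R:mR=X\}$. If $X\notin mA(K_0)$, then all $m(m+1)$ lines of this plane are conjugate.
\end{proof}

\section{Independence of isogenous sections}\label{sect_indep}

For a prime $m\neq p$, let $Z_m$ be the $k$-scheme of triples $(b,j,\phi)$, where $b\in B$, $j\in Y$, and $\phi\colon E_b\to\cE_j$ is an isogeny of degree $m$.

The choice of the kernel $C$ of $\phi$ is a finite \'etale cover of $B$ of degree $m+1$, and $j(E_b/C)$ is nonconstant on each of its components. Where $j=j(E_b/C)$ lies in $Y$, the choice of an isomorphism $E_b/C\cong\cE_j$ is an \'etale double cover. So $Z_m$ is a smooth curve, and $Z_m\to Y$ is flat and quasi-finite.

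Fix an algebraic closure $\Omega$ of $k(j)$. A \emph{generic $m$-isogeny} is an $\Omega$-point $(\beta,j,\phi)$ of $Z_m$ above the generic point of $Y$. We regard $\beta$ as an embedding $K\to\Omega$. The field of definition $F_\phi$ of this point satisfies
\begin{equation}\label{eq_degrees}
[F_\phi:\beta(K)]\leq2(m+1),\qquad[F_\phi:k(j)]\leq2d(m+1).
\end{equation}
The first bound comes from the description above. For the second, adjoin to $k(j)$ first the kernel of $\hat\phi$, which determines $j(E_\beta)$, then $\beta$, and then the isomorphism $\cE/\ker\hat\phi\cong E_\beta$. The same count shows that there are at most $2d(m+1)$ generic $m$-isogenies.

\begin{prop}\label{prop_indep}
Let $F_0\subset\Omega$ be an extension of $k(j)$ of degree at most $\Delta$. Let $m\neq p$ be a prime with $m>\max(m_0,2d+1,2\Delta+1)$, and let $(\beta,j,\phi)$ be a generic $m$-isogeny. Then no nonzero multiple of $Q=\phi(P_\beta)$ lies in $\cE(F_0)$.
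\end{prop}

\begin{proof}
Let $F=F_0F_\phi$. By \eqref{eq_degrees},
\[
[F:F_0]\leq2d(m+1)<m^2-1,\qquad[F:\beta(K)]\leq2\Delta(m+1)<m^2-1.
\]
So Lemma \ref{lem_small_ext} applies both to $\cE$ over $F_0$ and to $E_\beta$ over $\beta(K)$.

Suppose that $nQ\in\cE(F_0)$, with $n\geq1$ minimal. By part (2) of the lemma, $m\nmid n$. Since $nQ=\phi(nP_\beta)$, part (3) gives $nQ=mQ'$ for some $Q'\in\cE(F_0)$. Applying $\hat\phi$, we find
\[
mnP_\beta=m\hat\phi(Q').
\]
By part (1), $nP_\beta=\hat\phi(Q')$. Now part (3), applied to $\hat\phi$, gives $nP\in mE(K)$. Since $m\nmid n$, we get $P\in mE(K)$, contrary to Lemma \ref{lem_indiv}.
\end{proof}

\begin{defn}
A set of primes $m_1<\dots<m_\kappa$, all different from $p$, is \emph{sparse} if $m_1>\max(m_0,2d+1)$ and
\[
m_i>1+2\prod_{h<i}2d(m_h+1)\qquad\text{for all }i.
\]
\end{defn}

Subsets of sparse sets are sparse. For each $M$, there is a sparse set of size $M$ whose elements are bounded in terms of $D$ and $M$. Indeed, choose $M+1$ primes satisfying the inequalities, and discard $p$ if it occurs.

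\begin{prop}\label{prop_relations}
Let $m_1<\dots<m_\kappa$ be sparse, and let $X\geq1$. Consider the points $j\in Y(k)$ for which there exist $b_i\in B(k)$, isogenies $\phi_i\colon E_{b_i}\to\cE_j$ of degree $m_i$, and integers $|n_i|\leq X$, not all zero, such that
\[
\sum_{i=1}^\kappa n_i\,\phi_i(P_{b_i})=0.
\]
There are $O(X^{\kappa+2})$ such points, where the constant depends only on $D$ and the $m_i$.
\end{prop}

\begin{proof}
The data $(j,b_i,\phi_i)$ form a $k$-point of $Z=Z_{m_1}\times_Y\dots\times_YZ_{m_\kappa}$. Since $Z$ is flat and quasi-finite over $Y$, each irreducible component is a curve dominating $Y$. By \eqref{eq_degrees} and the remark following it, the number of components and their degrees over $Y$ are bounded. So it suffices to count points on the normalization $Z'$ of one component.

Embed the function field $F$ of $Z'$ in $\Omega$ over $k(j)$. We obtain generic isogenies $(\beta_i,j,\phi_i)$ and points $Q_i=\phi_i(P_{\beta_i})\in\cE(F)$. The points $Q_1,\dots,Q_{i-1}$ are defined over an extension of $k(j)$ of degree at most $\prod_{h<i}2d(m_h+1)$. By Proposition \ref{prop_indep}, no nonzero multiple of $Q_i$ lies in their span. Hence the $Q_i$ are linearly independent.

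The heights $\hat h_F(Q_i)=m_i[F:\beta_i(K)]\,\hat h_K(P)$ are bounded. So for each of the $O(X^\kappa)$ vectors $(n_i)$, the point $Q=\sum n_iQ_i$ is nonzero and has height $O(X^2)$. By \eqref{eq_height}, the function $x(Q)$ has $O(X^2)$ poles. Every point of $Z'$ at which $Q$ specializes to $0$ is one of these poles.
\end{proof}

\section{The prime divisors of the index}\label{sect_index}

Let $b\in B(\F_q)$. A prime $\ell$ divides $i(b)$ exactly when $P_b$ fails to generate $E_b(\F_q)/\ell E_b(\F_q)$. This happens exactly when $b$ has at least one of the following two types for $\ell$.
\begin{itemize}
\item \emph{Type I}: $E_b(\F_q)$ contains $(\Z/\ell\Z)^2$. In this case $\ell\mid q-1$, by the Weil pairing.
\item \emph{Type II}: $\ell$ divides $\#E_b(\F_q)$, and $P_b\in\ell E_b(\F_q)$.
\end{itemize}

\subsection{Small primes}

\begin{lemma}\label{lem_torsion}
Let $n$ be a prime power, and let $1\leq t\leq n^2$. The number of $b\in B(\F_q)$ such that $E_b(\F_q)$ has at least $t$ points of order $n$ is $O\bigl((q+n^2\sqrt q)/t\bigr)$.
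\end{lemma}

\begin{proof}
Use the modular curve $X_1(n)$ if $p\nmid n$, and the Igusa curve of level $n$ if $p\mid n$. Each is geometrically irreducible of genus $O(n^2)$ \cite[Chapters 10 and 12]{KM}, so it has $O(q+n^2\sqrt q)$ rational points. Each value $j(E_b)\in Y$ that occurs accounts for at least $t/2$ of these points. In the Igusa case we use the fact that $E_b$ is the $n$-th Frobenius twist of a unique curve over $\F_q$. Finally, $b\mapsto j(E_b)$ is at most $d$-to-$1$.
\end{proof}

\begin{lemma}\label{lem_medium}
Let $z\geq\max(m_0,d,2)$. The number of $b\in B(\F_q)$ that have type I for some prime $\ell>z$, or type II for some prime $z<\ell\leq q^{1/16}$, is $O(q/z+q^{15/16})$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem_torsion} with $t=\ell^2-1$, there are $O(q/\ell^2+\sqrt q)$ points of type I for $\ell$. Summing over the prime divisors $\ell>z$ of $q-1$ gives $O(q/z+\sqrt q\log q)$. By the same lemma with $t=p-1$, there are $O(q/p+p\sqrt q)$ points of type II for $\ell=p$. This is acceptable when $z<p\leq q^{1/16}$.

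Now let $\ell>z$ and $\ell\neq p$. Let $B_\ell$ be the curve of triples $(b,e,R)$, where $e\in E_b$ has order $\ell$ and $\ell R=P_b$. It is finite \'etale over $B$ of degree less than $\ell^4$. By Lemmas \ref{lem_indiv} and \ref{lem_kummer}, it is geometrically irreducible.

Its function field over $k$ is generated by $K$ and the coordinates of $e$ and $R$. The field $K$ is generated by $O(1)$ functions of degree $O(1)$. Since $\ell e=0$ and $\ell R=P$, the coordinates of $e$ and $R$ have degree $O(\ell^4)$, by \eqref{eq_height} and the Weierstrass equation. Thus $B_\ell$ is birational to a projective curve of degree $O(\ell^4)$, and its genus is $O(\ell^8)$. The Weil bound gives $\#B_\ell(\F_q)\leq q+O(\ell^8\sqrt q)$.

A point of type II has at least $(\ell-1)\ell$ rational preimages in $B_\ell$. So there are $O(q/\ell^2+\ell^6\sqrt q)$ such points. Now sum over $z<\ell\leq q^{1/16}$.
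\end{proof}

\subsection{Large primes}\label{sub_large}

\begin{prop}\label{prop_large}
The set $\cB$ of points $b\in B(\F_q)$ that have type II for some prime $\ell>q^{1/16}$ has cardinality $o(q)$.
\end{prop}

\begin{proof}
Fix $M\geq1$ and a sparse set $\cM$ of $M$ primes, bounded in terms of $D$ and $M$. In this proof, implied constants may also depend on $M$, and $q$ is large. We will show that
\begin{equation}\label{eq_goal}
\#\cB\leq\frac{47d}{\sqrt M}\,q+o(q).
\end{equation}
Since $M$ is arbitrary, this suffices. We discard from $\cB$ the $O(1)$ points $b$ for which $E_b$, or a quotient of $E_b$ by a subgroup of order $m\in\cM$, has invariant $0$ or $1728$.

\smallskip\noindent\emph{Step 1: Counting isogenies.}
For $j\in Y(\F_q)$ and $m\in\cM$, let $\nu_m(j)$ be the number of $\F_q$-rational subgroups of order $m$ in $\cE_j$. This number is unchanged by quadratic twist.

Let $m\neq m'$ be in $\cM$. The quantities $\nu_m$, $\nu_m(\nu_m-1)$ and $\nu_m\nu_{m'}$ count the rational points in the fibers of three finite \'etale covers of $Y$. These covers are geometrically irreducible by Igusa's theorem. They are open subsets of $X_0(m)$, $X_0(m^2)$ and $X_0(mm')$, so they have bounded genus. Hence each of the three quantities has sum $q+O(\sqrt q)$ over $Y(\F_q)$. Writing $\nu=\sum_{m\in\cM}\nu_m$, we obtain
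\begin{equation}\label{eq_moments}
\sum_j\sum_{m\in\cM}\nu_m(j)^2=2Mq+O(\sqrt q),\qquad\sum_j(\nu(j)-M)^2=Mq+O(\sqrt q).
\end{equation}

\smallskip\noindent\emph{Step 2: There are many edges.}
An \emph{edge} is a pair $(b,C)$, where $b\in\cB$ and $C\subset E_b$ is a rational subgroup of some order $m\in\cM$. Its \emph{label} is $m$, and its \emph{head} is $j(E_b/C)\in Y(\F_q)$. By \eqref{eq_moments} and Cauchy--Schwarz, the number of edges is
\begin{equation}\label{eq_lower}
\sum_{b\in\cB}\nu(j(E_b))\geq M\,\#\cB-d\sum_j|\nu(j)-M|\geq M\,\#\cB-d\sqrt M\,q-o(q).
\end{equation}

\smallskip\noindent\emph{Step 3: Most heads see few labels.}
Call $m$ \emph{active} at $j$ if some edge has label $m$ and head $j$. We claim that only $O(q^{255/256})$ values of $j$ have at least $1024$ active primes.

Let $j$ be such a value. For each active $m$, choose an edge $(b,C)$ with label $m$ and head $j$, and a prime $\ell>q^{1/16}$ for which $b$ has type II. The curve $A=E_b/C$ is one of the two elliptic curves over $\F_q$ with invariant $j$. The prime $\ell$ divides
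\[
\#E_b(\F_q)=\#A(\F_q)\leq2q,
\]
and this number has at most $16$ prime factors greater than $q^{1/16}$. So there are at most $32$ possibilities for the pair $(A,\ell)$, and some $32$ active primes $m_1<\dots<m_{32}$ give the same pair.

We thus have $\F_q$-isogenies $\phi_i\colon E_{b_i}\to A$ of degree $m_i$, with $P_{b_i}\in\ell E_{b_i}(\F_q)$. All the points $\phi_i(P_{b_i})$ lie in the group $\ell A(\F_q)$, whose order is at most $2q/\ell\leq2q^{15/16}$. Let $X=(2q^{15/16})^{1/32}$. There are more than $2q^{15/16}$ integer vectors in $[0,X]^{32}$, so two of them give the same linear combination of these points. Their difference is a nontrivial relation
\[
\sum_{i=1}^{32}n_i\,\phi_i(P_{b_i})=0,\qquad|n_i|\leq X.
\]
Identify $A$ with $\cE_j$ over $k$, and apply Proposition \ref{prop_relations} to each $32$-element subset of $\cM$. This leaves $O(X^{34})=O(q^{255/256})$ possibilities for $j$, as claimed.

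\smallskip\noindent\emph{Step 4: There are few edges.}
An edge $(b,C)$ with label $m$ and head $j$ determines the rational subgroup $C'=E_b[m]/C$ of $\cE_j$. Conversely, $C'$ determines $j(E_b)=j(\cE_j/C')$, which leaves at most $d$ choices of $b$. The pair $(b,C')$ then determines $C$, because all automorphisms involved are $\pm1$. So at most $d\,\nu_m(j)$ edges have label $m$ and head $j$.

The exceptional heads of Step 3 carry $o(q)$ edges in total. At any other head, Cauchy--Schwarz gives
\[
\sum_{m\text{ active}}\nu_m(j)\leq32\Bigl(\sum_{m\in\cM}\nu_m(j)^2\Bigr)^{1/2}.
\]
By Cauchy--Schwarz again and \eqref{eq_moments}, there are at most $32d\sqrt{2M}\,q+o(q)$ edges. Since $32\sqrt2+1<47$, comparison with \eqref{eq_lower} proves \eqref{eq_goal}.
\end{proof}

Lemma \ref{lem_medium} and Proposition \ref{prop_large} show that, for $z\geq\max(m_0,d,2)$,
\begin{equation}\label{eq_tail}
\#\{b\in B(\F_q): i(b)\text{ has a prime factor greater than }z\}=O(q/z)+o(q).
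\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Choose $z$ so that \eqref{eq_tail} is at most $\epsilon q/2$ for large $q$. Let $a\geq1$ and $L=(z!)^{2a}$. Suppose that $i(b)>L$ and that all prime factors of $i(b)$ are at most $z$. Then $\ell^{2a}$ divides $\#E_b(\F_q)$ for some prime $\ell\leq z$. Since $E_b(\F_q)$ is generated by two elements, it has a point of order $\ell^a$, and hence at least $\ell^a/2$ such points. By Lemma \ref{lem_torsion}, this happens for $O(zq/2^a+z^{a+1}\sqrt q)$ points $b$. Choose $a$ large, and then $q_1$ large.
\end{proof}

\section{The density of primitive places}\label{sect_density}

\begin{proof}[Proof of Theorem \ref{thm_LT}]
Since $j(E)$ is nonconstant, we may delete finitely many points from $B$ and assume that every fiber is ordinary. We first express the condition $\ell\mid i(b)$ in terms of Frobenius.
\begin{itemize}
\item For $\ell\neq p$, consider the finite \'etale cover $\{R:\ell R=P\}$ of $B$. Frobenius at $b$ acts on its fiber by an affine map of determinant $q$. The point $b$ has type I when this map is a translation, and type II when it has at least $\ell$ fixed points.
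\item For $\ell=p$, consider the finite \'etale cover $V^{-1}(P)$, where $V\colon E^{(p)}\to E$ is the Verschiebung. We have $pE_b(\F_q)=V(E_b^{(p)}(\F_q))$. So $p\mid i(b)$ exactly when Frobenius acts trivially on the fiber. The Galois group of this cover has order dividing $p(p-1)$.
\end{itemize}

Let $G_y$ be the Galois group of the compositum of these covers for $\ell\leq y$. By the Chebotarev theorem \cite[\S9.7]{KS}, the Frobenius classes of the points of $B(\F_{q_0^r})$ equidistribute in a coset of the geometric subgroup of $G_y$. This coset depends periodically on $r$. Let $c_y(r)$ be the proportion of its elements that satisfy none of the conditions above. Then
\begin{equation}\label{eq_cheb}
\#\{b\in B(\F_q):\text{no prime }\ell\leq y\text{ divides }i(b)\}=c_y(r)\,q+O_y(\sqrt q).
\end{equation}
Fix $z\geq\max(p,5,m_0,d)$, and put $c=c_z$. If $P$ is primitive at some $b\in B(\F_{q_0^r})$, then the Frobenius class of $b$ shows that $c(r)>0$.

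Let $\ell>z$ be prime. By Lemmas \ref{lem_indiv} and \ref{lem_kummer}, the geometric Galois group of the $\ell$-th cover is $\F_\ell^2\rtimes\SL_2(\F_\ell)$, which is generated by elements of order $\ell$. The order of $G_{\ell-1}$ is prime to $\ell$. So the two geometric groups have no nontrivial common quotient. By Goursat's lemma, the coset in $G_\ell$ is the product of the coset in $G_{\ell-1}$ with the set of all $\ell^3(\ell^2-1)$ affine maps of determinant $q$.

We count the maps in this set that force $\ell\mid i(b)$.
\begin{itemize}
\item If $\ell\nmid q-1$, there are $\ell(\ell+1)$ linear parts with eigenvalue $1$. For each, exactly $\ell$ translation parts produce a line of fixed points.
\item If $\ell\mid q-1$, there are $\ell^2$ translations. There are also $\ell^2-1$ nontrivial unipotent linear parts, each with $\ell$ suitable translation parts.
\end{itemize}
In both cases the proportion is $w_\ell(q)$. Hence
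\[
c_y(r)=c(r)\prod_{z<\ell\leq y}(1-w_\ell(q)).
\]
By \eqref{eq_tail}, the count \eqref{eq_cheb} differs from the number of primitive points by $O(q/y)+o(q)$. Since $w_\ell(q)=O(\ell^{-2})$, the theorem follows on letting $r\to\infty$ and then $y\to\infty$.
\end{proof}

\section{Integrable maps of the plane}\label{sect_planar}

\begin{proof}[Proof of Corollary \ref{cor_planar}]
The smooth model of the generic fiber is a torsor under its Jacobian $E$. Since $j(E)$ is nonconstant, each automorphism of this model is a translation or an involution. So $f$ is the translation by a point $P$ of infinite order. After shrinking $B$, we get a torsor $\tilde X_B\to B$ under $E\to B$, birational to $X$, on which $f$ becomes the translation $\tilde f$ by $P$.

Over a finite field each fiber has a rational point. So the fiber above $b\in B(\F_q)$ consists of $i(b)$ orbits, each of length $\#E_b(\F_q)/i(b)$.

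(1) Over a finite field, the claim follows from Theorem \ref{thm_main} and the Hasse bound. Over a number field, we spread out $\tilde X_B$ and $(B,E,P)$. For almost all primes, the reduction has the same complexity and has nonconstant $j$-invariant. We must check that $P$ keeps infinite order. Since $\hat h(P)>0$, we can choose $n$ such that $\deg x(nP)$ exceeds the error term in \eqref{eq_height}. This degree is preserved at almost all primes, so the reduction of $P$ has positive height. Theorem \ref{thm_main} now applies uniformly to the reductions.

(2) Resolve the fibration by a sequence of blowups $\pi\colon\tilde X\to\PP^2$. We may take $\tilde X_B$ to be the part of $\tilde X$ above $B$. Let $Z=\pi^{-1}(\Ind f)\cap\tilde X_B$. After shrinking $B$, this set is finite over $B$, with at most $e$ points in each fiber, say. Away from $Z$ we have $f\circ\pi=\pi\circ\tilde f$. So for $x\in\tilde X_B$, the point $\pi(x)$ lies in $\DynDom(f)$ exactly when the forward $\tilde f$-orbit of $x$ avoids $Z$. Also, $\pi$ identifies $\tilde X_B(\F_q)$ with $\PP^2(\F_q)$ up to $O(q)$ points.

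For the lower bound, fix a prime $\ell>\max(2e,z)$, where $z$ is as in Section \ref{sect_density}. As computed there, a proportion $w_\ell(q)+o(1)\geq\ell^{-2}+o(1)$ of the fibers have $\ell\mid i(b)$. In each of them, at least half of the orbits avoid $Z$.

For the upper bound, we first show that $Z$ dominates $B$. There is no nonconstant morphism from $\PP^2$ to a curve, so some exceptional curve of $\pi$ dominates $B$. Its images under the iterates of $\tilde f$ are distinct, because $P$ has infinite order. Hence some exceptional curve dominating $B$ is sent by $\tilde f$ to a curve that is not exceptional. Its center in $\PP^2$ must lie in $\Ind f$.

So $Z$ contains a geometrically irreducible curve that dominates $B$ and is defined over some $\F_{q_0^{r_0}}$. If $r$ is a large multiple of $r_0$, then at least $q/2e$ fibers contain a rational point of $Z$. By Theorem \ref{thm_main}, at least $q/4e$ of them have $i(b)\leq L$, where $L$ is independent of $r$. Each of these contains an orbit of length at least $q/2L$ that meets $Z$. Thus at least $q^2/(8eL)-O(q)$ rational points lie outside $\DynDom(f)$.
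\end{proof}

\section{Collapse of the pentagram map}\label{sect_penta}

In this section, $p$ is a fixed odd prime and $q=p^r\to\infty$. Implied constants may depend on $p$ and $n$.

\subsection{A criterion for collapse}
Let $n\geq4$. We quote the following results of \cite{Wei}, namely Theorem 3.6, Corollary 5.6, Theorem 6.4, Lemma 7.1, and Theorems 7.3 and 7.5. All the objects below are defined over $\F_p$.
\begin{itemize}
\item The moduli space of twisted $n$-gons is $\cT_n=(\PP^1\smallsetminus\{0,1,\infty\})^{2n}$, with coordinates $x_i,y_i$.
\item There is a $3\times3$ Lax matrix $T_0(v,\zeta)$, with entries in $\cO(\cT_n)[\zeta^{-1}]$. We normalize it by the unit $\prod x_i$, so that its trace is $1$ at $\zeta=\infty$. The coefficients of $Q(\lambda,\zeta)=\zeta^n\det(\lambda-T_0)$ then define an $f$-invariant morphism $H\colon\cT_n\to S=\A^{2n-g}$. Here $g=n-1$ for odd $n$, and $g=n-2$ for even $n$.
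\item For generic $s\in S$, the curve $Q=0$ is integral, and its normalization $C_s$ has genus $g$.
\item The eigenvectors of $T_0$ define a map $C_{H(v)}\to\PP^2$ for generic $v$, and the pullback $\Psi(v)$ of $\cO(1)$ has degree $g+2$. The map $(H,\Psi)$ from $\cT_n$ to the relative Picard scheme is dominant and generically finite.
\item We have $\Psi(f^2(v))=\Psi(v)+P_{H(v)}$, where $P_s=2W_2-2O_1$ for odd $n$, and $P_s=W_2+W_3-2O_1$ for even $n$. Here $O_1$ is the zero of $\zeta$ at which $\lambda$ is finite, and $W_2$, $W_3$ are the poles of $\zeta$ at which $\lambda=0$.
\end{itemize}

Choose a dense open $S^\circ\subset S$ over which the $C_s$ form a smooth projective family $\mathcal C$, the polynomial $Q$ is irreducible, the map $\zeta\colon C_s\to\PP^1$ is separable of degree $3$, and $P_s$ is defined. Let $U=H^{-1}(S^\circ)$.

\begin{lemma}\label{lem_theta}
The map $\Psi$ extends to a morphism on $U$. For every $v\in U$, the class $\theta(v)=\Psi(v)\otimes\zeta^*\cO(-1)$, of degree $g-1$, is not effective.
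\end{lemma}

\begin{proof}
The variety $\mathcal C\times_{S^\circ}U$ is smooth. So the eigenvector map from it to $\PP^2$ is given by three sections of a line bundle $\cL$, which vanish together only where the map is undefined. The morphism $v\mapsto\cL_v$ extends $\Psi$, and $\deg\cL_v=g+2$ for all $v\in U$.

Fix $v\in U$. The three sections give a map $\cO^3\to\zeta_*\cL_v$ of rank $3$ bundles on $\PP^1$. For general $\zeta$, the matrix $T_0(v,\zeta)$ has three distinct eigenvalues. There the eigenvector map is regular and the three eigenvectors are independent. So our map of bundles is injective. Both bundles have Euler characteristic $3$, so it is an isomorphism. Hence $H^0(\theta(v))=H^0(\PP^1,\cO(-1)^3)=0$.
\end{proof}

\begin{lemma}\label{lem_cosets}
Let $C$ be a smooth projective curve of genus $g\geq2$ over $\F_q$, with $q$ large, and let $G$ be a subgroup of $J=\Pic^0(C)(\F_q)$. The number of rational classes $x$ of degree $g-1$ such that $x+G$ contains no effective class is $O_g(q^{g+1}/\#G)$.
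\end{lemma}

\begin{proof}
Use a divisor of degree $1$ to identify the classes of each degree with $J$. Let $a(x)$ be the number of effective divisors of degree $g-1$ in the class $x$. For a character $\chi$ of $J$, the sum $\hat a(\chi)=\sum_xa(x)\chi(x)$ is the coefficient of $T^{g-1}$ in $L(T,\chi)$. If $\chi\neq1$, then by Weil's theorem this $L$-function is a polynomial of degree $2g-2$ whose inverse roots have modulus $\sqrt q$. So $|\hat a(\chi)|\ll q^{(g-1)/2}$. On the other hand, $\hat a(1)\gg q^{g-1}$.

Let $I=[J:G]$, and let $\bar a$ be the function on $J/G$ obtained by summing $a$ over cosets. Its mean is $\mu=\hat a(1)/I$. By Parseval's identity, $\sum|\bar a-\mu|^2\ll q^{g-1}$. So $\bar a$ vanishes on $O(I^2/q^{g-1})$ cosets. These contain $O\bigl((\#J)^2/(q^{g-1}\#G)\bigr)$ elements, and $\#J\ll q^g$.
\end{proof}

\begin{prop}\label{prop_criterion}
Suppose that $\ord(P_s)/q\to\infty$ in probability, for $s$ uniform in $S^\circ(\F_q)$. Then $\#(\DynDom(f)\cap\cT_n(\F_q))=o(q^{2n})$.
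\end{prop}

\begin{proof}
Let $v\in\DynDom(f)\cap U(\F_q)$ and $s=H(v)$. All iterates of $v$ lie in $U$, and $\theta(f^{2t}(v))=\theta(v)+tP_s$ for all $t\geq0$. By Lemma \ref{lem_theta}, the coset $\theta(v)+\langle P_s\rangle$ contains no effective class. Outside a proper closed subset, the fibers of $(H,\theta)$ have bounded cardinality. So Lemma \ref{lem_cosets} gives
\[
\#(\DynDom(f)\cap\cT_n(\F_q))\ll q^{2n-1}+q^g\sum_{s\in S^\circ(\F_q)}\min\Bigl(1,\frac q{\ord P_s}\Bigr).
\]
Since $\dim S=2n-g$, the right side is $o(q^{2n})$.
\end{proof}

\subsection{Orders of points in genus two}
Choose $h$ uniformly among the monic quartics over $\F_q$ for which $u\,h(u)$ is squarefree. Let $J_h$ be the Jacobian of the curve $w^2=u\,h(u)$, and choose $P$ uniformly in $J_h(\F_q)$.

\begin{prop}\label{prop_genus2}
The ratio $\ord(P)/q$ tends to infinity in probability.
\end{prop}

\begin{proof}
Write $J_h(\F_q)\cong\prod_{i=1}^4\Z/n_i\Z$, with $n_4\mid n_3\mid n_2\mid n_1$. The order of this group is $N=q^2+O(q^{3/2})$. Let $\rho_\ell$ be its $\ell$-rank.

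By translating $u$, we may equally well choose a monic squarefree quartic $h_0$ and a non-root $t$ of $h_0$, and take the curve $w^2=(u-t)h_0(u)$. For fixed $h_0$, we use two facts about this pencil.
\begin{itemize}
\item For odd $\ell\neq p$, the $\ell$-torsion is tamely ramified and has geometric monodromy $\Sp_4(\F_\ell)$. This is Yu's theorem; see \cite[Theorem 4.1 and Lemma 4.2]{Hall}.
\item For every $\ell\neq p$, the $\ell$-adic geometric monodromy is Zariski dense, and hence open, in $\Sp_4(\Z_\ell)$ \cite[Theorem 10.1.16]{KS}.
\end{itemize}
The monodromy of the whole family contains that of any pencil.

For odd $\ell\neq p$, the points of order $\ell$ therefore form a geometrically irreducible cover of each pencil, of genus $O(\ell^4)$. The Weil bound gives
\begin{equation}\label{eq_first}
\Ex(\ell^{\rho_\ell}-1)=1+O(\ell^4/\sqrt q).
\end{equation}

\smallskip\noindent\emph{Step 1: $n_1/n_2\to\infty$ in probability, and $\max_{N_0}\Pr(N=N_0)\to0$.}
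Fix a prime $\ell\geq5$ other than $p$. The group $\Sp_4(\F_\ell)$ has $\ell$ orbits on linearly independent pairs of vectors. By Lang--Weil,
\[
\Ex\bigl[(\ell^{\rho_\ell}-1)(\ell^{\rho_\ell}-\ell)\bigr]\leq\ell+o(1).
\]
So the event $\rho_\ell\geq2$ contributes at most $1/(\ell-1)+o(1)$ to \eqref{eq_first}. It follows that, for large $q$,
\[
\frac1{2\ell}\leq\Pr(\rho_\ell=1)\leq\Pr(\rho_\ell\geq1)\leq\frac12.
\]
For finitely many such primes, the geometric monodromy is $\prod\Sp_4(\F_\ell)$, by Goursat's lemma. So the $\rho_\ell$ are asymptotically independent, by the Chebotarev theorem.

The sum $\sum1/\ell$ diverges. So for any bound, with probability $1-o(1)$ some prime $\ell$ above that bound has $\rho_\ell=1$, and this prime divides $n_1/n_2$. Moreover, any prescribed pattern of divisibility of $N$ by a fixed finite set of these primes has probability at most $\prod(1-\frac1{2\ell})+o(1)$. This proves both claims.

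\smallskip\noindent\emph{Step 2: $n_3$ is bounded in probability.}
Let $\ell$ be a prime dividing $n_3$, so that $\rho_\ell\geq3$. Then $\ell\neq p$. The Weil pairing is nontrivial on the rational $\ell$-torsion, so $\ell\mid q-1$. Fix $z\geq2$ and $\eta>0$, and consider three ranges.

By \eqref{eq_first}, we have $\Pr(\rho_\ell\geq3)\ll\ell^{-3}+\ell/\sqrt q$ for odd $\ell$. At most three prime factors of $q-1$ exceed $q^{1/4}$. So the primes $z<\ell\leq\eta\sqrt q$ contribute probability $O(z^{-2}+\eta)+o(1)$.

For large $q$, at most two prime factors $\ell$ of $q-1$ exceed $\eta\sqrt q$. For these, the condition $\ell^3\mid N$ leaves $O(1+\eta^{-3})$ possible values of $N$. By Step 1, they contribute probability $o(1)$.

Finally, let $\ell\leq z$. By openness, the number of monodromy orbits on points of order $\ell^a$ is at most a constant $c_\ell$, independent of $a$. So the expected number of rational points of order $\ell^a$ is at most $c_\ell+o(1)$. If $\ell^a\mid n_3$, then there are at least $\ell^{3a}/2$ such points. Hence $\Pr(\ell^a\mid n_3)\leq2c_\ell\ell^{-3a}+o(1)$.

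Taking $z$ large, $\eta$ small, and then $a$ large proves the claim.

\smallskip\noindent\emph{Step 3: $n_1/\ord(P)$ is bounded in probability.}
Project $P$ to $\Z/n_1\Z$, and let $I$ be the index of the subgroup that its image generates. Then $\ord(P)\geq n_1/I$. Given $h$, a prime power $\ell^a$ dividing $n_1$ divides $I$ with probability $\ell^{-a}$. Therefore
\[
\Ex\log I\leq\Ex\sum_{\ell\mid N}\frac{\log\ell}{\ell-1}.
\]
The primes $\ell>\log q$ contribute $O(\log N/\log q)=O(1)$, and the primes $2$ and $p$ contribute $O(1)$. For the other primes, \eqref{eq_first} gives $\Pr(\ell\mid N)\ll1/\ell$. So $\Ex\log I=O(1)$.

\smallskip
We have $n_1^2=N\cdot(n_1/n_2)/(n_3n_4)$. So Steps 1 and 2 show that $n_1/q\to\infty$ in probability, and Step 3 completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_collapse}]
For $n=4$, the spectral polynomial of \cite[Corollary 5.6]{Wei} is
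\[
Q=\lambda^3\zeta^4+(H_1\zeta^2+H_2\zeta^3-\zeta^4)\lambda^2+(H_3\zeta^2+H_4\zeta+H_5)\lambda-H_6.
\]
Put $u=\lambda\zeta^2$, and define
\[
\alpha=u^2-H_3u+H_6,\qquad\beta=H_2u+H_4,\qquad\gamma=u^2+H_1u+H_5.
\]
Then $\zeta^2Q=-\alpha\zeta^2+u\beta\zeta+u\gamma$. In terms of $w=\alpha\zeta-u\beta/2$, the spectral curve becomes
\[
w^2=u\,h(u),\qquad h=\alpha\gamma+u\beta^2/4,
\]
and $h$ is a monic quartic. Shrink $S^\circ$ so that $u\,h(u)$ is squarefree, $\alpha$ has distinct nonzero roots, and $\beta$ does not vanish at either root.

The point $O_1$ is the Weierstrass point $(u,w)=(0,0)$. The points $W_2,W_3$ are given by $\alpha(u)=0$ and $w=u\beta(u)/2$. Thus $P_s$ is the class of $W_2+W_3$ minus the canonical class.

Since $W_2$ and $W_3$ have different $u$-coordinates, the divisor $W_2+W_3$ is the only effective divisor in its class. So the pair $(h,P_s)$ determines $\alpha$ and $\beta$, and then $\gamma$. This shows that $s\mapsto(h,P_s)$ injects $S^\circ(\F_q)$ into the set of pairs $(h,P)$ with $P\in J_h(\F_q)$. Both sets have $(1+o(1))q^6$ elements, and every $J_h(\F_q)$ has $(1+o(1))q^2$ elements. By Proposition \ref{prop_genus2}, $\ord(P_s)/q\to\infty$ in probability. Proposition \ref{prop_criterion} finishes the proof.
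\end{proof}

\subsection{Larger polygons}
For $n\geq5$, the Jacobians of the spectral curves lie in a proper subvariety of the moduli space of principally polarized abelian varieties. An isogeny of small degree will usually leave the family, so the argument of Section \ref{sub_large} does not apply. We expect the conclusion of Theorem \ref{thm_main} to hold nevertheless.

\begin{conj}
For all $n\geq4$ and odd $p$, the index of $\langle P_s\rangle$ in $\Pic^0(C_s)(\F_q)$ is bounded in probability as $q=p^r\to\infty$.
\end{conj}

Since $g\geq2$, this conjecture and Proposition \ref{prop_criterion} would give the collapse conjecture for every $n$ in odd characteristic.

\begin{thebibliography}{99}

\bibitem{AGM} A. Akbary, D. Ghioca, and V. K. Murty, \emph{Reductions of points on elliptic curves}, Math. Ann. 347 (2010).

\bibitem{BIJ} R. Benedetto, P. Ingram, R. Jones, M. Manes, J. H. Silverman, and T. J. Tucker, \emph{Current trends and open problems in arithmetic dynamics}, Bull. Amer. Math. Soc. 56 (2019).

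\bibitem{Bil} H. Bilharz, \emph{Primdivisoren mit vorgegebener Primitivwurzel}, Math. Ann. 114 (1937).

\bibitem{GM84} R. Gupta and M. R. Murty, \emph{A remark on Artin's conjecture}, Invent. Math. 78 (1984).

\bibitem{GM86} R. Gupta and M. R. Murty, \emph{Primitive points on elliptic curves}, Compositio Math. 58 (1986).

\bibitem{Hall} C. Hall, \emph{Big symplectic or orthogonal monodromy modulo $\ell$}, Duke Math. J. 141 (2008); arXiv:math/0608718.

\bibitem{HV} C. Hall and J. F. Voloch, \emph{Towards Lang--Trotter for elliptic curves over function fields}, Pure Appl. Math. Q. 2 (2006).

\bibitem{HB} D. R. Heath-Brown, \emph{Artin's conjecture for primitive roots}, Quart. J. Math. Oxford 37 (1986).

\bibitem{Hoo} C. Hooley, \emph{On Artin's conjecture}, J. Reine Angew. Math. 225 (1967).

\bibitem{Igu} J. Igusa, \emph{Fibre systems of Jacobian varieties III}, Amer. J. Math. 81 (1959).

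\bibitem{JRV} D. Jogia, J. A. G. Roberts, and F. Vivaldi, \emph{An algebraic geometric approach to integrable maps of the plane}, J. Phys. A 39 (2006).

\bibitem{KM} N. M. Katz and B. Mazur, \emph{Arithmetic Moduli of Elliptic Curves}, Ann. of Math. Stud. 108, 1985.

\bibitem{KS} N. M. Katz and P. Sarnak, \emph{Random Matrices, Frobenius Eigenvalues, and Monodromy}, AMS Colloq. Publ. 45, 1999.

\bibitem{KMS} B. Kerr, J. Mello, and I. E. Shparlinski, \emph{On elements of large order on elliptic curves and multiplicative dependent images of rational functions over finite fields}, Illinois J. Math. 65 (2021).

\bibitem{LT} S. Lang and H. Trotter, \emph{Primitive points on elliptic curves}, Bull. Amer. Math. Soc. 83 (1977).

\bibitem{OST} V. Ovsienko, R. Schwartz, and S. Tabachnikov, \emph{The pentagram map: a discrete integrable system}, Comm. Math. Phys. 299 (2010).

\bibitem{RV} J. A. G. Roberts and F. Vivaldi, \emph{A combinatorial model for reversible rational maps over finite fields}, Nonlinearity 22 (2009); arXiv:0905.4135.

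\bibitem{Sch} R. Schwartz, \emph{The pentagram map}, Experiment. Math. 1 (1992).

\bibitem{Shi} T. Shioda, \emph{On the Mordell--Weil lattices}, Comment. Math. Univ. St. Pauli 39 (1990).

\bibitem{Sol} F. Soloviev, \emph{Integrability of the pentagram map}, Duke Math. J. 162 (2013).

\bibitem{Wei} M. H. Weinreich, \emph{The algebraic dynamics of the pentagram map}, Ergodic Theory Dynam. Systems 43 (2023); arXiv:2104.06211.

\end{thebibliography}

\end{document}
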